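\documentclass[10pt]{amsart}
\usepackage{amssymb}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\QED}{\rule{0.4em}{2ex}}
\newenvironment{pff}{{\emph{Proof:}}}{\QED\medskip}

\newcommand{\Z}{{\mathbf{Z}}}
\newcommand{\R}{{\mathbf{R}}}
\newcommand{\C}{{\mathbf{C}}}
\newcommand{\T}{{\mathbf{T}}}
\newcommand{\JS}{{\mathcal{Z}}}
\newcommand{\cD}{{\mathcal{D}}}
\newcommand{\af}{\alpha}
\newcommand{\bt}{\beta}
\newcommand{\dt}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\mdim}{{\mathrm{mdim}}}
\newcommand{\rank}{{\mathrm{rank}}}
\newcommand{\supp}{{\mathrm{supp}}}
\newcommand{\Aff}{{\mathrm{Aff}}}
\newcommand{\re}{{\mathrm{Re}}\,}

\title[Real rank zero and mean dimension]{Real rank zero and mean
dimension for crossed products by minimal homeomorphisms}
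\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\setcounter{section}{-1}

\begin{abstract}
We obtain three results on the real rank of crossed products by minimal
homeomorphisms, with no restriction on the mean dimension.

(1)
Every minimal homeomorphism of an infinite compact metric space has a
minimal extension with the same mean dimension whose crossed product has
real rank zero.
Real rank zero is thus compatible with every value of the mean dimension.

(2)
There is a minimal homeomorphism whose crossed product has real rank zero
and stable rank one, but has perforated $K_0$-group and does not absorb
the Jiang-Su algebra.

(3)
There is a minimal homeomorphism whose crossed product does not have real
rank zero, although $K_0$ has dense range in the affine functions on the
trace simplex.

The main tool is an explicit projection in the crossed product,
constructed from a unitary matrix valued cocycle which is a coboundary.
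\end{abstract}

\maketitle

\section{Introduction}

Let $h$ be a minimal homeomorphism of an infinite compact metric space
$X$, and set $A = C^* (\Z, X, h)$.
For finite dimensional $X$, Phillips used direct limits of recursive
subhomogeneous algebras to show that traces determine the strict order on
$K_0 (A)$ (Theorem~0.2 of \cite{Ph1}).
Stable rank and comparison are now understood for arbitrary $X$.
The algebra $A$ always has stable rank one (\cite{AL}, \cite{LN}).
If $X$ is finite dimensional \cite{TW}, or more generally if the mean
dimension $\mdim (h)$ of \cite{LW} is zero \cite{EN}, then $A$ absorbs the
Jiang-Su algebra $\JS$.
Comparison can fail when the mean dimension is positive \cite{GK}, and the
recent preprint \cite{OA} shows that the radius of comparison of $A$ is
exactly $\frac{1}{2} \mdim (h)$.

This paper is about the real rank.
Let $\rho \colon K_0 (A) \to \Aff (T (A))$ be the pairing with the tracial
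states, and consider the following conditions.
\begin{itemize}
\item[(a)]
$\mdim (h) = 0$ and $\rho$ has dense range.
\item[(b)]
$A$ has real rank zero.
\item[(c)]
$\rho$ has dense range.
\end{itemize}
Condition~(a) implies~(b) by \cite{EN} and \cite{R2}.
Condition~(b) implies~(c), using the divisibility of projections in
\cite{PR}.
For finite dimensional $X$ all three are equivalent, by the theorem of Lin
and Phillips \cite{LP}.
There is a good reason to expect that (b) implies~(a) in general: for the
closely related class of simple AH algebras with diagonal maps, real rank
zero does force mean dimension zero \cite{N1}.

We show that neither implication can be reversed.
In fact, real rank zero places no restriction on the mean dimension, and
can be achieved above any given system.

\begin{thm}\label{T1}
Let $h$ be a minimal homeomorphism of an infinite compact metric space $X$.
Then $(X, h)$ is a factor of a minimal system
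$(\widetilde{X}, \widetilde{h})$, with $\widetilde{X}$ compact metric,
such that:
\begin{itemize}
\item[(1)]
$C^* (\Z, \widetilde{X}, \widetilde{h})$ has real rank zero.
\item[(2)]
$\mdim (\widetilde{h}) = \mdim (h)$.
\item[(3)]
$\widetilde{X}$ is the inverse limit of a sequence of extensions by
compact Lie groups, starting at $X$.
\end{itemize}
\end{thm}

Together with \cite{OA}, this gives crossed products with real rank zero
and any prescribed radius of comparison (Corollary~\ref{E4}).
The following consequence is proved directly, without \cite{OA}.

\begin{thm}\label{T2}
There is a minimal homeomorphism of an infinite compact metric space whose
crossed product $A$ has real rank zero and stable rank one, and has the
following properties:
\begin{itemize}
\item[(1)]
There is a projection $q \in M_4 (A)$ such that $\tau (q) = 2$ for every
tracial state $\tau$, but $1_A$ is not equivalent to a subprojection
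of~$q$.
\item[(2)]
There is $\eta \in K_0 (A)$ such that $2 \eta > 0$ but $\eta \not\geq 0$.
\item[(3)]
$A$ is not $\JS$-stable, and has infinite nuclear dimension.
\end{itemize}
\end{thm}

Thus real rank zero cannot replace finite dimensionality in the results of
\cite{Ph1} on the order on $K_0$.
Whether real rank zero implies $\JS$-stability for simple separable nuclear
C*-algebras is asked in \cite{STW}.
Theorem~\ref{T2} shows that it does not, even for crossed products by a
single minimal homeomorphism.

The construction for Theorem~\ref{T1} uses the unitary groups $U (k)$ for
all $k$.
Extensions by circles are enough to obtain condition~(c), but they are not
enough to obtain real rank zero.

\begin{thm}\label{T3}
There is a minimal homeomorphism of an infinite compact metric space whose
crossed product $A$ does not have real rank zero, although
$\rho (K_0 (A))$ is dense in $\Aff (T (A))$.
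\end{thm}

We use the following notation.
A {\emph{minimal system}} $(X, h)$ always has $X$ infinite, compact, and
metric.
The canonical unitary $u$ of the crossed product satisfies
$u f u^* = f \circ h^{-1}$.
An element has {\emph{propagation at most $L$}} if it has the form
$\sum_{| l | \leq L} f_l u^l$, where the $f_l$ are matrices over $C (X)$.
For $x \in X$, the representation $\pi_x$ of $M_k (C^* (\Z, X, h))$ on
$l^2 (\Z, \C^k)$ is given by
\[
(\pi_x (f) \xi)_n = f (h^n x) \xi_n
\qquad {\text{and}} \qquad
(\pi_x (u) \xi)_n = \xi_{n - 1}.
\]
It is faithful, since the crossed product is simple.
Traces are extended to matrices without normalization.
We write $\precsim$ and $\sim$ for Cuntz subequivalence and equivalence.

The main step is the following.
Let $a \in M_k (C (X))$ satisfy $0 \leq a \leq 1$, and suppose that the
cocycle $e^{2 \pi i a}$ is a coboundary.
Then the crossed product contains a projection which is $1$ where $a = 1$
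and $0$ where $a = 0$ (Proposition~\ref{P1}).
Any such cocycle becomes a coboundary on an extension whose fiber is a
compact Lie group.
The fiber is finite dimensional and there are local sections, so the
extension changes neither the mean dimension nor the obstructions to
comparison carried by long orbit segments.

Several ideas are borrowed.
Proposition~\ref{P1} is in the spirit of Rieffel's projections \cite{Rf}.
Its proof is a transfer matrix argument, and can be compared with the
opening of spectral gaps in \cite{ABD}.
The Voronoi construction of towers comes from \cite{GLT} and \cite{N2}.
The cutting argument in Section~3 is of the kind used for large subalgebras
in \cite{Ph2}, and the passage from Cuntz classes to real rank zero is from
\cite{CEI}.
The subshifts in Section~4 are those of \cite{LW} and \cite{GK}, and the
use of Chern classes goes back to Villadsen \cite{Vl}.

There are four further sections.
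Section~1 introduces the extensions and computes their mean dimension.
Section~2 constructs the projections.
In Section~3 we reduce real rank zero to a statement about matrices over
$C (X)$, and prove Theorem~\ref{T1}.
The examples, including Theorems~\ref{T2} and~\ref{T3}, are in Section~4.

\section{Unitary extensions and mean dimension}

In this section we describe the extensions to be used, and show that an
inverse limit of them has the same mean dimension as the original system.

\begin{dfn}\label{A1}
Let $(X, h)$ be a minimal system, and let $w \colon X \to U (k)$ be
continuous.
We call $w$ a {\emph{coboundary}} if there is a continuous
$z \colon X \to U (k)$ such that $z (h x) = w (x) z (x)$ for all $x$.
A {\emph{unitary extension}} of $(X, h)$ by $w$ is the restriction of the
skew product
\[
h_w (x, z) = (h x, \, w (x) z)
\]
to a minimal subset $X' \subset X \times U (k)$.
\end{dfn}

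The pullback of $w$ to $X'$ is a coboundary, as one sees by using the
second coordinate.
It remains a coboundary on any further extension.

\begin{lem}\label{A2}
In the situation of Definition~\ref{A1}, there is a closed subgroup
$K \subset U (k)$ such that each fiber of $X' \to X$ is a single coset
$z K$.
The map $X' \to X$ has a continuous section over a neighborhood of each
point.
\end{lem}

\begin{pff}
The map is onto because $h$ is minimal.
Right translations commute with $h_w$, so they permute its minimal sets.
Set $K = \{ g \in U (k) \colon X' g = X' \}$.
If $(x, z)$ and $(x, z')$ are in $X'$, then $X' z^* z'$ meets $X'$, so
$z^* z' \in K$.
Therefore the fiber over $x$ is a coset.
The resulting map $X \to U (k) / K$ has closed graph, and so is continuous.
Compose it with local sections of $U (k) \to U (k) / K$.
\end{pff}

Call a Borel set $E \subset X$ {\emph{$\ep$-small}} if $\mu (E) < \ep$ for
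every invariant Borel probability measure $\mu$.
We use two standard consequences of weak* compactness.
A closed $\ep$-small set has a closed $\ep$-small neighborhood.
Also, every sufficiently long orbit segment spends less than a fraction
$\ep$ of its time in a given closed $\ep$-small set.

\begin{lem}\label{A3}
Let $(X, h)$ be a minimal system, let $U \subset X$ be open and nonempty,
let $N$ be a positive integer, and let $\ep > 0$.
Then there is an open set $B \subset X$ such that:
\begin{itemize}
\item[(1)]
The sets $B, \, h (B), \, \dots, \, h^{N - 1} (B)$ are disjoint.
\item[(2)]
The complement of their union is $\ep$-small.
\item[(3)]
$B$ is a finite disjoint union of translates of open subsets of $U$.
\end{itemize}
\end{lem}

\begin{pff}
Choose an integer $M > 2 N / \ep$.
Choose a continuous function $\ph \colon X \to [0, 1]$ which is $1$ on a
nonempty open set, and whose support lies in $U$ and is disjoint from its
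first $M - 1$ translates.
By minimality, there is $R$ such that every orbit segment of length $R$
contains a point at which $\ph = 1$.
For $x \in X$ and $m, n \in \Z$, set
\[
s_x (n, m) = R^2 \ph (h^n x) - (m - n)^2.
\]
For fixed $x$ and $m$, the maximum over $n$ is strictly positive.
So every maximizer $n$ satisfies $\ph (h^n x) > 0$ and $| m - n | < R$.
Let $W_x (n)$ be the set of $m$ for which $n$ is a maximizer.
If $n' \neq n$, then $s_x (n, m) - s_x (n', m)$ is a nonconstant affine
function of $m$.
Therefore $W_x (n)$ is an interval in $\Z$, and $n$ is the only maximizer
at each point of $W_x (n)$ other than its end points.

For $j \in \Z$, let $B_j$ be the set of $x$ such that $0$ is the only
maximizer for every $m$ with $j N \leq m < (j + 1) N$.
This set is open, is contained in $U$, and is empty for large $| j |$.
If $y \in h^m (B_j)$ with $j N \leq m < (j + 1) N$, then $- m$ is the only
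maximizer of $n \mapsto s_y (n, 0)$.
So all these sets $h^m (B_j)$ are disjoint.
It follows that $B = \bigcup_j h^{j N} (B_j)$ satisfies (1) and~(3).

For any $x$ and $n$, all but at most $2 N$ of the points $m \in W_x (n)$
lie in an interval $n + [j N, \, (j + 1) N)$ which is contained in
$W_x (n)$ and contains neither end point.
For such $m$ we have $h^n x \in B_j$, so $h^m x$ lies in one of the sets
in~(1).
The intervals $W_x (n)$ cover $\Z$.
The indices $n$ of the nonempty ones are at least $M$ apart, and $W_x (n)$
lies within distance $R$ of $n$.
So every orbit visits the complement in~(2) with upper density at most
$2 N / M < \ep$.
The ergodic theorem now gives~(2).
\end{pff}

We recall the definition of mean dimension from \cite{LW}.
For a finite open cover $\af$, let $\cD (\af)$ be the least integer $d$
such that $\af$ has a finite open refinement in which no point belongs to
more than $d + 1$ sets.
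By Propositions~2.3 and~2.4 of \cite{LW}, we have $\cD (\af) \leq d$ if and
only if there is a continuous map to a compact metric space of dimension at
most $d$, each fiber of which is contained in a member of $\af$.
Set
\[
\af^n = \bigvee_{i = 0}^{n - 1} h^{- i} (\af),
\qquad
\mdim (h, \af) = \lim_{n \to \infty} \frac{\cD (\af^n)}{n},
\qquad
\mdim (h) = \sup_{\af} \mdim (h, \af).
\]

\begin{prp}\label{A4}
Let $(X_0, h_0) = (X, h)$ be a minimal system, and for $j \geq 0$ let
$(X_{j + 1}, h_{j + 1})$ be a unitary extension of $(X_j, h_j)$.
Then the inverse limit $(\widetilde{X}, \widetilde{h})$ is a minimal system
and $\mdim (\widetilde{h}) = \mdim (h)$.
\end{prp}

\begin{pff}
An inverse limit of minimal systems is minimal.

We first prove $\mdim (\widetilde{h}) \leq \mdim (h)$.
Every finite open cover of $\widetilde{X}$ is refined by the pullback of
a cover of some $X_j$.
So it is enough to consider a single unitary extension
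$X' \subset X \times U (k)$, with the maximum metric.
Let $\bt$ be a finite open cover of $X'$, with Lebesgue number $\lambda$,
and fix $N$.
Choose $\dt > 0$ such that points of $X'$ at distance less than $\dt$ stay
at distance less than $\lambda / 2$ for $N$ steps.
Let $\af$ be a finite open cover of $X$ by sets of diameter less
than~$\dt$.
Let $F$ be a map from $X$ to a space of dimension at most $\cD (\af^n)$
whose fibers are contained in members of $\af^n$.
Send a point $(x, z) \in X'$ to the tuple consisting of $F (x)$ and the
second coordinates of the points $h_w^{i N} (x, z)$ for
$0 \leq i \leq n / N$.
Two points with the same image stay at distance less than $\lambda / 2$ for
$n$ steps.
Therefore
\[
\cD (\bt^n) \leq \cD (\af^n) + (n / N + 1) k^2.
\]
So $\mdim (h_w, \bt) \leq \mdim (h) + k^2 / N$, and $N$ is arbitrary.

For the reverse inequality, let $\af$ be a finite open cover of $X$, and
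let $\widetilde{\af}$ be its pullback to $\widetilde{X}$.
Fix $N$, and set $D = \cD (\widetilde{\af}^N)$.
It suffices to show that
\begin{equation}\label{Eq1}
\mdim (h, \af) \leq (D + 1) / N,
\end{equation}
since we may then let $N \to \infty$.

Choose a closed refinement of $\widetilde{\af}^N$ in which no point belongs
to more than $D + 1$ sets.
By compactness, the images of these sets in $X_j$ have the same property
when $j$ is large.
Enlarging them slightly gives an open cover $\bt$ of $X_j$ with this
property which refines the pullback of $\af^N$.
By Lemma~\ref{A2}, the map $X_j \to X$ has a section over some nonempty
open set $U$.
Let $\ep > 0$, and choose $B$ as in Lemma~\ref{A3}.
By part~(3) of that lemma, there is a continuous section
$\sigma \colon B \to X_j$.

Choose a continuous $\chi \colon X \to [0, 1]$ which has $\ep$-small
support and is strictly positive on the complement of
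$\bigcup_{i = 0}^{N - 1} h^i (B)$.
Then there is a continuous $\psi \colon X \to [0, 1]$, with compact support
in $B$, such that every zero of $\chi$ has the form $h^i x$ with
$0 \leq i < N$ and $\psi (x) > 0$.
Let $(\ph_V)_{V \in \bt}$ and $(\ph_W)_{W \in \af}$ be partitions of unity
subordinate to $\bt$ and $\af$, and define
\[
G (x) = \big( \psi (x) \ph_V (\sigma (x)) \big)_{V \in \bt}
\qquad {\text{and}} \qquad
H (x) = \big( \chi (x) \ph_W (x) \big)_{W \in \af},
\]
with $G = 0$ off $B$.
A nonzero coordinate of $G (x)$ determines a member of $\af^N$ containing
$x$, and a nonzero coordinate of $H (x)$ determines a member of $\af$
containing $x$.
So each fiber of the map
\[
x \mapsto \big( G (h^i x), \, H (h^i x) \big)_{- N < i < n}
\]
is contained in a member of $\af^n$.
For large $n$, each value of this map has at most
\[
(D + 1) (n / N + 2) + \ep (n + N) \, {\mathrm{card}} (\af)
\]
nonzero coordinates.
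The image thus lies in a finite union of coordinate subspaces of at most
this dimension.
Divide by $n$, let $n \to \infty$, and then let $\ep \to 0$, to
get~(\ref{Eq1}).
\end{pff}

\section{Projections from coboundaries}

This section contains the construction on which Theorem~\ref{T1} rests.
The operator $- \cos (\pi a)$ is $1$ where $a = 1$ and $- 1$ where
$a = 0$.
We make it invertible by coupling different points of each orbit, without
changing it at those two extremes.
The coupling is chosen so that the transfer matrix for the equation of the
kernel is $e^{2 \pi i a}$.

\begin{prp}\label{P1}
Let $(X, h)$ be a minimal system, and set $A = C^* (\Z, X, h)$.
Let $a \in M_k (C (X))$ satisfy $0 \leq a \leq 1$, and suppose that
$w = e^{2 \pi i a}$ is a coboundary.
Then there is a projection $p \in M_k (A)$ such that, for all
$y \in M_k (A)$:
\begin{itemize}
\item[(1)]
If $a y = y$ then $p y = y$.
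\item[(2)]
If $a y = 0$ then $p y = 0$.
\end{itemize}
\end{prp}

\begin{pff}
Choose a continuous $z \colon X \to U (k)$ with $z (h x) = w (x) z (x)$.
Multiplying $z$ on the right by a constant, we may assume that $z = 1$ at
some point.
Then the set
\[
V = \big\{ x \in X \colon
  \re z (x) = \tfrac{1}{2} (z (x) + z (x)^*)
  \ {\text{is positive definite}} \big\}
\]
is open and nonempty.
Choose a continuous $t \colon X \to [0, 1]$ which is $1$ off $V$ and is $0$
on some nonempty open set.
By minimality, there is $R$ such that every orbit segment of length $R$
contains a zero of $t$.
So $v = t u$ satisfies $v^R = 0$.
Define
\[
s = - \cos (\pi a),
\qquad
c = \sin (\pi a),
\qquad
\Gamma = i \big[ (1 - v)^{-1} - (1 - v^*)^{-1} \big],
\]
and
\[
b = s + c^{1 / 2} \, \Gamma \, c^{1 / 2}.
\]
Here $c \geq 0$, and $b$ is a selfadjoint element of $M_k (A)$ with
propagation at most~$R$.
If $a y = y$ then $c^{1 / 2} y = 0$ and $b y = y$.
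If $a y = 0$ then $c^{1 / 2} y = 0$ and $b y = - y$.
So it is enough to prove that $b$ is invertible, for then we may take
$p = \chi_{(0, \infty)} (b)$.

Suppose $b$ is not invertible.
For every $x$, the operator $\pi_x (b)$ is block diagonal, with a new block
starting at each $n$ for which $t (h^n x) = 0$.
The blocks have length at most $R$.
Translating blocks to the origin, we obtain points $x_j \in X$ and unit
vectors $\xi^{(j)}$, supported in $[0, R)$, such that
$\| \pi_{x_j} (b) \xi^{(j)} \| \to 0$.
By compactness, there are $x \in X$ and a nonzero finitely supported vector
$\xi$ with $\pi_x (b) \xi = 0$.
We show that this is impossible.

For a function $f$ on $X$, write $f_n = f (h^n x)$.
Define finitely supported sequences in $\C^k$ by
\[
\eta = \pi_x (c^{1 / 2}) \xi,
\qquad
\af = \pi_x (1 - v)^{-1} \eta,
\qquad
\bt = \pi_x (1 - v^*)^{-1} \eta.
\]
Then
\begin{equation}\label{Eq2}
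\af_n - t_n \af_{n - 1} = \eta_n = \bt_n - t_{n + 1} \bt_{n + 1}.
\end{equation}
The equation $\pi_x (b) \xi = 0$ says that
\begin{equation}\label{Eq3}
s_n \xi_n + i c_n^{1 / 2} (\af_n - \bt_n) = 0.
\end{equation}
Set
\begin{align*}
d_n^- & = t_n \af_{n - 1} - \bt_n = \af_n - \bt_n - \eta_n, \\
d_n^+ & = \af_n - t_{n + 1} \bt_{n + 1} = \af_n - \bt_n + \eta_n, \\
\sigma_n & = t_n \af_{n - 1} + \bt_n = \af_n + t_{n + 1} \bt_{n + 1}.
\end{align*}
The second equality in each line comes from~(\ref{Eq2}).
Multiplying~(\ref{Eq3}) by $2 c_n^{1 / 2}$ gives
\[
s_n (d_n^+ - d_n^-) + i c_n (d_n^+ + d_n^-) = 0.
\]
Since $s + i c = - e^{- \pi i a}$ and $s - i c = - e^{\pi i a}$, this says
that
\begin{equation}\label{Eq4}
d_n^+ = w_n d_n^-.
\end{equation}

We also have $z_{n + 1} = w_n z_n$.
So we can define real numbers $q_n$ by either of the two expressions
\[
q_n = \re \langle z_n^* d_n^-, \, \sigma_n \rangle
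    = \re \langle z_{n + 1}^* d_n^+, \, \sigma_n \rangle.
\]
Use the second expression for $q_{n - 1}$ and the first for $q_n$.
This gives
\begin{align*}
q_{n - 1} & = \re \big\langle z_n^* (\af_{n - 1} - t_n \bt_n), \,
                   \af_{n - 1} + t_n \bt_n \big\rangle, \\
q_n & = \re \big\langle z_n^* (t_n \af_{n - 1} - \bt_n), \,
                   t_n \af_{n - 1} + \bt_n \big\rangle.
\end{align*}
The cross terms in these two formulas are equal, so
\[
q_{n - 1} - q_n = (1 - t_n^2)
  \big[ \langle (\re z_n) \af_{n - 1}, \, \af_{n - 1} \rangle
        + \langle (\re z_n) \bt_n, \, \bt_n \rangle \big].
\]
If $t_n = 1$ the right hand side is zero.
If $t_n < 1$ then $h^n x \in V$, so $\re z_n$ is positive definite.
Thus all these differences are nonnegative.
Their sum is zero, because $q_n = 0$ for large $| n |$.
We conclude that
\begin{equation}\label{Eq5}
\af_{n - 1} = \bt_n = 0 \qquad {\text{whenever}} \ t_n < 1.
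\end{equation}

We now show by induction that $\af_{n - 1} = \bt_n = 0$ for all $n$.
This is true when $n$ is sufficiently negative.
If it is true for $n$, then $d_n^- = \sigma_n = 0$, and so $d_n^+ = 0$
by~(\ref{Eq4}).
Hence $\af_n = 0$ and $t_{n + 1} \bt_{n + 1} = 0$.
If $t_{n + 1} = 1$ this gives $\bt_{n + 1} = 0$, and otherwise
$\bt_{n + 1} = 0$ by~(\ref{Eq5}).

It follows from~(\ref{Eq2}) that $\eta = 0$, so $c_n \xi_n = 0$ for all
$n$.
It follows from~(\ref{Eq3}) that $s_n \xi_n = 0$ for all $n$.
Since $s^2 + c^2 = 1$, we get $\xi = 0$.
This contradiction shows that $b$ is invertible.
\end{pff}

\section{Real rank zero}

Proposition~\ref{P1} applies only to matrices over $C (X)$.
In this section we show that, in the presence of stable rank one, these are
enough to detect real rank zero.
We then prove Theorem~\ref{T1}.

We use the following standard properties of Cuntz comparison; see
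\cite{R1} and Section~1 of \cite{Ph2}.
\begin{itemize}
\item[(C1)]
If $x$ and $y$ are selfadjoint and $x \leq y$, then $x_+ \precsim y_+$.
\item[(C2)]
If $a, b \geq 0$, then $a + b \precsim a \oplus b$, with equivalence if
$a b = 0$.
\item[(C3)]
For any $x$ and any $\ep \geq 0$, we have
$(x^* x - \ep)_+ \sim (x x^* - \ep)_+$.
\item[(C4)]
If $a \precsim b$ and $\ep > 0$, there is $\dt > 0$ such that
$(a - \ep)_+ \precsim (b - \dt)_+$.
\end{itemize}
We also use dynamical comparison for minimal homeomorphisms, which holds
with no assumption on the space \cite{Nr}.
It says that if $E \subset X$ is closed, $O \subset X$ is open, and
$\mu (E) < \mu (O)$ for every invariant Borel probability measure $\mu$,
then $E$ can be covered by finitely many open sets having pairwise disjoint
translates contained in $O$.

In the next three results, $(X, h)$ is a minimal system and
$A = C^* (\Z, X, h)$.

\begin{lem}\label{B1}
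Let $c \in A$ be positive and nonzero.
Then there is $\gamma > 0$ such that $f \precsim c$ for every positive
$f \in C (X)$ whose support is $\gamma$-small.
\end{lem}

\begin{pff}
Let $E \colon A \to C (X)$ be the standard conditional expectation.
It is faithful, so we may assume $\| E (c) \| = 1$.
Choose $c'$ with finite propagation such that
$\| c - c' \| < \frac{1}{4}$.
Choose a continuous $\ph \colon X \to [0, 1]$ which is $1$ at a point where
$E (c) = 1$, and whose support is so small that
$\ph c' \ph = \ph^2 E (c')$.
Then $\| \ph c \ph - \ph^2 E (c) \| < \frac{1}{2}$.
So $f_0 = \big( \ph^2 E (c) - \frac{1}{2} \big)_+$ is nonzero, and
$f_0 \precsim c$ by~(C1).

Let $O$ be the set on which $f_0 > 0$.
Finitely many translates of $O$ cover $X$, so there is $\gamma > 0$ such
that $\mu (O) \geq \gamma$ for every invariant $\mu$.
Suppose $\supp (f)$ is $\gamma$-small.
Using dynamical comparison and a partition of unity, write
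$f = \sum_i f_i$ for positive functions $f_i$ having translates
$f_i \circ h^{- n_i}$ with disjoint supports in $O$.
Then
\[
f \precsim \bigoplus_i f_i \sim \sum_i f_i \circ h^{- n_i}
  \precsim f_0 \precsim c.
\]
\end{pff}

\begin{lem}\label{B2}
Let $a \in A$ be positive, let $\ep > 0$, and suppose that the spectrum of
$a$ meets $(0, \ep / 2)$.
Then there are $k$ and a positive element $d \in M_k (C (X))$ such that
$(a - \ep)_+ \precsim d \precsim a$.
\end{lem}

\begin{pff}
Set $a_1 = (a - \ep / 2)_+$.
Applying to $a$ a nonnegative function which is nonzero exactly on
$(0, \ep / 2)$, we obtain a nonzero positive element $c$ with
$a_1 \oplus c \precsim a$.
Choose $\gamma$ for $c$ as in Lemma~\ref{B1}.
Choose a selfadjoint element $a'$, with propagation at most $L$ for some
$L$, such that $\| a' - a_1 \| \leq \ep / 4$.

Choose $N > L$ with $L / N < \gamma / 2$.
Choose $B$ as in Lemma~\ref{A3}, for this $N$ and with $\gamma / 2$ in
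place of $\ep$.
The complement of
\[
Y = \bigcup_{i = 0}^{N - L - 1} h^i (B)
\]
is closed and $\gamma$-small.
So there is a continuous $g \colon X \to [0, 1]$, with support in $Y$, such
that $1 - g^2$ has $\gamma$-small support.
In particular, $1 - g^2 \precsim c$.

Set $d_0 = (g a' g - \ep / 4)_+$.
We have
\[
g a_1 g - \ep / 2 \leq g a' g - \ep / 4 \leq g a_1 g,
\]
so $(g a_1 g - \ep / 2)_+ \precsim d_0 \precsim a_1$.
Also,
\[
a_1 - \ep / 2 \leq \big( a_1^{1 / 2} g^2 a_1^{1 / 2} - \ep / 2 \big)_+
   + a_1^{1 / 2} (1 - g^2) a_1^{1 / 2}.
\]
Using (C1), (C2), and~(C3), we get
\[
(a - \ep)_+ = (a_1 - \ep / 2)_+
  \precsim d_0 \oplus (1 - g^2) \precsim a_1 \oplus c \precsim a.
\]

It remains to show that $d_0$ is Cuntz equivalent to a matrix over $C (X)$.
Let $r$ be the row $(1, u, \dots, u^{N - 1})$.
Since $C_0 (B) u^l C_0 (B) = 0$ for $0 < | l | < N$, the formula
$\Phi (f) = r f r^*$ defines a homomorphism
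$\Phi \colon M_N (C_0 (B)) \to A$.
For $f \geq 0$ we have $\Phi (f) \sim f^{1 / 2} r^* r f^{1 / 2} = f$.
If $\ph \in C (X)$ and $0 \leq l \leq L$, then $g \ph u^l g$ is a sum of
elements of $u^{j + l} C_0 (B) u^{- j}$ with $0 \leq j < N - L$.
So it is in the range of $\Phi$.
Taking adjoints and sums shows that $g a' g$ is in the range of $\Phi$.
Hence $d_0 = \Phi (f)$ for some positive $f$, and we take
$d = f \oplus (1 - g^2)$.
\end{pff}

\begin{prp}\label{B3}
Suppose that for every $k$, every positive $d \in M_k (C (X))$, and every
$\dt > 0$, there is a projection $p \in M_k (A)$ such that
$(d - \dt)_+ \precsim p \precsim d$.
Then $A$ has real rank zero.
\end{prp}

\begin{pff}
Let $a \in A$ be positive and nonzero, and let $\ep > 0$.
We claim that there is a projection $p$ in some $M_k (A)$ such that
$(a - 2 \ep)_+ \precsim p \precsim a$.
If the spectrum of $a$ misses $(0, \ep / 2)$, take the spectral projection
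$\chi_{[\ep / 2, \infty)} (a)$.
Otherwise choose $d$ as in Lemma~\ref{B2}.
By~(C4), there is $\dt > 0$ with $(a - 2 \ep)_+ \precsim (d - \dt)_+$, and
the hypothesis then provides $p$.

Set $D = \overline{a A a}$.
Since $p \precsim a$, we may replace $p$ by an equivalent projection in
$D$.
Then $(a - 2 \ep)_+ \precsim p$ holds in $D$, because $D$ is hereditary.
The algebra $A$ has stable rank one (\cite{AL}, \cite{LN}), and so does
$D$, which is stably isomorphic to $A$.
By Proposition~2.4 of \cite{R1}, there is a unitary $y$ in the unitization
of $D$ such that $y (a - 3 \ep)_+ y^* \in p D p$.
The projection $q = y^* p y \in D$ satisfies
$q (a - 3 \ep)_+ = (a - 3 \ep)_+$, so $\| a - q a \| \leq 3 \ep$.

Since $A$ is separable, every hereditary subalgebra has the form
$\overline{a A a}$.
We have shown that each one has an approximate identity consisting of
projections.
So $A$ has real rank zero by Theorem~2.6 of \cite{BP}.
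\end{pff}

{\emph{Proof of Theorem~\ref{T1}:}}
For $n \geq 1$, let $g_n \colon [0, \infty) \to [0, 1]$ be the continuous
function which is $0$ on $[0, 2 / n]$, is $1$ on $[3 / n, \infty)$, and is
linear in between.
We construct a sequence of unitary extensions, starting at
$(X_0, h_0) = (X, h)$.
Once $X_j$ has been constructed, choose a countable set $S_j$ which
contains a dense set of positive elements of $M_k (C (X_j))$ for every $k$.
At each step, take a unitary extension by the pullback of one of the
cocycles
\[
e^{2 \pi i g_n (d)}, \qquad n \geq 1, \quad d \in S_j,
\]
arising from the present stage or an earlier one.
By a diagonal enumeration, we can arrange that every one of these cocycles
is used.
Let $(\widetilde{X}, \widetilde{h})$ be the inverse limit, and let $A$ be
its crossed product.
Parts~(2) and~(3) follow from Proposition~\ref{A4} and Lemma~\ref{A2}.

For part~(1), we verify the hypothesis of Proposition~\ref{B3}.
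Let $d_0 \in M_k (C (\widetilde{X}))$ be positive, and let $n \geq 1$.
Choose $j$ and $d \in S_j$ such that $\| d - d_0 \| \leq 1 / n$.
The cocycle $e^{2 \pi i g_n (d)}$ is a coboundary on $\widetilde{X}$.
Proposition~\ref{P1} therefore gives a projection $p \in M_k (A)$ such that
\[
p \, (d - 3 / n)_+ = (d - 3 / n)_+
\qquad {\text{and}} \qquad
p \, (2 / n - d)_+ = 0.
\]
The first equation implies $(d - 3 / n)_+ \precsim p$.
The second, together with the inequality
$(d - 1 / n)_+ \geq 1 / n - (2 / n - d)_+$, gives
$p \, (d - 1 / n)_+ \, p \geq \frac{1}{n} p$.
Using~(C1), we conclude that
\[
(d_0 - 4 / n)_+ \precsim (d - 3 / n)_+ \precsim p
   \precsim (d - 1 / n)_+ \precsim d_0.
\]
Since $n$ is arbitrary, $A$ has real rank zero.
\QED

\section{Examples and applications}

In this section we prove Theorems~\ref{T2} and~\ref{T3}.
Both start from a minimal subshift which contains large product sets.
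We recall the construction, which is from \cite{LW} and \cite{GK}.

\begin{lem}\label{E1}
Let $P$ be a compact metric space with more than one point.
Then there are an infinite minimal subshift $X \subset P^{\Z}$, a point
$x^* \in X$, and a set $I \subset \{ 0, 1, 2, \dots \}$, such that:
\begin{itemize}
\item[(1)]
${\mathrm{card}} (I \cap [0, n)) \geq \frac{3}{4} n$ for infinitely
many~$n$.
\item[(2)]
Every element of $P^{\Z}$ which agrees with $x^*$ off $I$ belongs to~$X$.
\end{itemize}
\end{lem}

\begin{pff}
We define sets of words $B_j \subset P^{l_j}$, each a product in which
every factor is either $P$ or a single point.
Set $B_1 = P$.
Given $B_j$, choose a concatenation $w_j$ of words from $B_j$ which
contains, to within $1 / j$ in each coordinate, every concatenation of two
words from $B_j$.
Set $B_{j + 1} = B_j^{m_j} \times \{ w_j \}$, with $m_j \geq 1$ so large
that the proportion of factors equal to $P$ remains greater than
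$\frac{3}{4}$.
Let $X$ be the set of sequences which, for every $j$, are concatenations of
words from $B_j$.
It is closed and shift invariant.
It is minimal, since each of its elements contains every $w_j$.

Since $B_j$ is the initial segment of $B_{j + 1}$, these sets determine a
product set indexed by the nonnegative integers.
Let $I$ be the set of indices at which the factor is $P$, and take the
right half of $x^*$ in this product set.
By compactness, we can choose a left half which for every $j$ is a
concatenation of words from $B_j$ ending at the index $- 1$.
Then (1) and~(2) hold, and~(2) shows that $X$ is infinite.
\end{pff}

We use the following fact about vector bundles.
Let $\xi_1, \dots, \xi_r$ be the pullbacks to $(S^2)^r$ of the Hopf line
bundle on the factors.
The $r$-th Chern class of $\xi_1 \oplus \cdots \oplus \xi_r$ is nonzero.
So any complex vector bundle which is stably isomorphic to this sum has
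rank at least~$r$.

\medskip

{\emph{Proof of Theorem~\ref{T2}:}}
Apply Lemma~\ref{E1} with $P = S^2 \times S^2$.
Let $\widetilde{X} = \varprojlim X_j$ be the extension of the resulting
subshift $X$ constructed in the proof of Theorem~\ref{T1}, and let $A$ be
its crossed product.
Then $A$ has real rank zero and stable rank one.
Let $q \in M_4 (C (X)) \subset M_4 (A)$ be the pullback, under
$x \mapsto x_0$, of the projection onto the bundle $\xi_1 \oplus \xi_2$
over $P$.
Then $\tau (q) = 2$ for all tracial states~$\tau$.

Suppose that $1_A$ is equivalent to a subprojection of $q$.
By approximation, there are $j$, $L$, and a column $y$ over
$C^* (\Z, X_j, h_j)$, with propagation at most $L$, such that
$\| y^* q y - 1 \| < 1$.
For $x \in X_j$, the operator $\pi_x (q y)$ is injective.
For each $n$, it maps the vectors supported in $[0, n)$ into the range of
$\bigoplus_{i = - L}^{n + L - 1} q (h_j^i x)$, and this restriction depends
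continuously on $x$.
So the trivial bundle of rank $n$ over $X_j$ embeds in
\[
E_n = \bigoplus_{i = - L}^{n + L - 1} q \circ h_j^i.
\]

By Lemma~\ref{A2}, the map $X_j \to X$ has a section over a neighborhood
of~$x^*$.
Choose $C$ such that this neighborhood contains every point of $X$ which
agrees with $x^*$ on $[- C, C]$.
Set $J = I \cap (C, n)$, and write $| J |$ for its cardinality.
The points which agree with $x^*$ off $J$ form a copy of $(S^2)^{2 | J |}$
in $X$, and the section lifts this copy to $X_j$.
On it, $E_n$ is the direct sum of the $2 | J |$ Hopf bundles and a trivial
bundle.
A complement of the trivial subbundle of rank $n$ has rank $n + 4 L$.
Therefore $2 | J | \leq n + 4 L$.
Since $C$ and $L$ do not depend on $n$, this contradicts
Lemma~\ref{E1}~(1).
Part~(1) is proved.

Set $\eta = [q] - [1_A]$.
Stable rank one implies cancellation, so $\eta \not\geq 0$ by part~(1).
A complex vector bundle of rank $4$ over the four dimensional complex $P$
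has a trivial summand of rank $2$.
So $2 \eta \geq 0$, and $2 \eta \neq 0$ because $\tau_* (\eta) = 1$.
This proves~(2).
Part~(3) follows, since a simple unital $\JS$-stable algebra has weakly
unperforated $K_0$-group \cite{GJS}, and finite nuclear dimension would
imply $\JS$-stability \cite{Wn}.
\QED

\begin{cor}\label{E4}
For every $r \in [0, \infty]$ there is a minimal homeomorphism with mean
dimension $r$ whose crossed product has real rank zero.
By \cite{OA}, the crossed product has radius of comparison $r / 2$.
\end{cor}

\begin{pff}
There are minimal systems with any prescribed mean dimension \cite{Kr}.
Apply Theorem~\ref{T1}.
\end{pff}

We now turn to Theorem~\ref{T3}.
The circle, unlike $U (k)$ for $k \geq 2$, has contractible universal
cover.
This allows us to close up a family of long orbit segments using only a
finite dimensional space of parameters.
We need the following form of Theorem~3.15 of \cite{Tm}.
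If $W$ is a compact metric space of dimension at most $j$, and $c$ is a
positive matrix over $C (W)$ whose rank is everywhere at most $r$, then
$c \precsim 1_{r + 9 j}$.
Here $1_m$ is a trivial projection of rank $m$.

\medskip

{\emph{Proof of Theorem~\ref{T3}:}}
Let $P$ be the closed unit ball in $\R^3$, and let $X$, $x^*$, and $I$ be
as in Lemma~\ref{E1}.
Let $h$ be the shift, and write $\T = \R / \Z$.

{\emph{Step 1: The system.}}
Starting with $(X_0, h_0) = (X, h)$, set
\[
X_{j + 1} = X_j \times \T
\qquad {\text{and}} \qquad
h_{j + 1} (x, \omega) = (h_j x, \, \omega + g_j (x)),
\]
for functions $g_j \in C (X_j, \R)$ to be chosen.
Suppose $h_j$ is minimal.
If $h_{j + 1}$ is not, then the group in Lemma~\ref{A2} is finite, and so
$e^{2 \pi i n g_j}$ is a coboundary for some $n \geq 1$.
Since $h_j$ has only countably many continuous eigenvalues, this can happen
for only countably many of the functions $g_j + \lambda$ with
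$\lambda \in \R$.
A diagonal enumeration therefore lets us choose the $g_j$ so that all the
$h_j$ are minimal, and so that the $g_j$ are dense in the continuous real
functions on $X_{\infty} = \varprojlim X_j$.
Let $A$ be the crossed product of $X_{\infty}$.

Each $e^{2 \pi i g_j}$ is a coboundary on $X_{\infty}$, say of a circle
valued function $z$.
Then $(x, t) \mapsto z (x) e^{2 \pi i t g_j (x)}$, for $0 \leq t \leq 1$,
defines a unitary on the mapping torus.
By the trace formula for the Thom isomorphism (\cite{Cn}; see also
\cite{Ex}), it gives $\eta_j \in K_0 (A)$ such that
$\tau_* (\eta_j) = \tau (g_j)$ for every tracial state $\tau$.
Every tracial state comes from an invariant measure, so the functions
$\tau \mapsto \tau (g_j)$ are dense in $\Aff (T (A))$.
Thus $\rho$ has dense range.

{\emph{Step 2: Pseudo-orbits.}}
For $y \in P$ set
\[
\kappa (y) = \begin{pmatrix} y_3 & y_1 - i y_2 \\
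                             y_1 + i y_2 & - y_3 \end{pmatrix}.
\]
Over the boundary $S^2$, this matrix has eigenvalues $\pm 1$, and the
eigenspaces for the eigenvalue $1$ form the Hopf bundle, up to orientation.
Define $a \in M_2 (C (X))$ by $a (x) = \kappa (x_0)$.
Suppose that $A$ has real rank zero.
Then so does $M_2 (A)$ \cite{BP}.
So there are $j$, $L$, and an invertible selfadjoint element
\[
b = \sum_{l = 0}^L \big( f_l u^l + u^{- l} f_l^* \big),
\qquad f_l \in M_2 (C (X_j)),
\]
such that $\| b - a \| < \frac{1}{2}$.

Give $X_j = X \times \T^j$ the maximum metric.
For $\dt \geq 0$, let $\Omega_{\dt}$ be the compact space of sequences
$(p_i)_{i \in \Z}$ in $X_j$ such that the distance from $h_j (p_i)$ to
$p_{i + 1}$ is at most $\dt$ for all $i$.
The shift acts on $\Omega_{\dt}$, and $\Omega_0$ is conjugate to $X_j$.
So $C^* (\Z, X_j, h_j)$ is the direct limit, as $\dt \to 0$, of the crossed
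products of the $\Omega_{\dt}$.
Regard $a$ and the $f_l$ as functions of $p_0$.
We may fix $\dt > 0$ such that, in the crossed product of $\Omega_{\dt}$,
the element $b$ is still invertible and $\| b - a \| < \frac{1}{2}$.

A point of $\Omega_{\dt}$ with period $m$ gives a representation on
$(\C^2)^{\Z / m \Z}$, in which $u$ is the cyclic shift.
In it, $a$ is the diagonal matrix with entries $a (p_i)$, and $f_l u^l$ has
the entry $f_l (p_i)$ in position $(i, \, i - l)$.

{\emph{Step 3: A family of periodic pseudo-orbits.}}
Choose $C$ such that points of $X$ which agree on $[- C, C]$ are at
distance at most $\dt / 2$.
Let $n$ be large, and set $J = I \cap (C, \, n - C)$.
For $y$ in the cube $Q = P^J$, let $x_y \in X$ be the point which is equal
to $y$ on $J$ and to $x^*$ elsewhere.

We have $h_j (x, \omega) = (h x, \, \omega + G (x, \omega))$, where each
coordinate of $G$ is a real function of $x$ and of the preceding
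coordinates of $\omega$.
The same formula defines a lift of $h_j$ to $X \times \R^j$, and we work
with this lift.
Write $(h^i x^*, \omega_i^*)$ for the orbit of $(x^*, 0)$.

For $0 \leq i < n$, let $p_i (y)$ be the $i$-th point of the orbit of
$(x_y, 0)$.
Let $\omega (y) \in \R^j$ be the second coordinate of the $n$-th point of
this orbit.
For $i \geq n$, set $p_i (y) = (h^i x^*, \omega_i)$, where
$\omega_n = \omega (y)$, and where $\omega_{i + 1}$ is obtained from
$\omega_i + G (h^i x^*, \omega_i)$ by moving each coordinate as far as
possible toward the corresponding coordinate of $\omega_{i + 1}^*$, but by
at most $\dt$.
The first coordinate of $\omega_i$ agrees with that of $\omega_i^*$ from
some time on, uniformly for $y \in Q$.
Because $G$ is triangular, the same is then true of the second coordinate,
and so on.
So $\omega_i = \omega_i^*$ for all large $i$ and all $y$.
By minimality, there is such a time $m > n + 2 L$ at which the image of
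$(h^m x^*, \omega_m^*)$ in $X_j$ is within $\dt / 2$ of $(x^*, 0)$.

By the choice of $C$, the images of $p_0 (y), \dots, p_{m - 1} (y)$ in
$X_j$, repeated periodically, form a point of $\Omega_{\dt}$.
This point depends continuously on $y$.
For $n \leq i < m$, the point $p_i (y)$ is a continuous function of
$\omega (y)$ alone.

{\emph{Step 4: The contradiction.}}
We now have a continuous family $b (y)$ of invertible selfadjoint matrices
over $Q$.
Since $Q$ is contractible, its positive spectral subspaces form a trivial
bundle, say of rank $e$.
Let $b_1$ and $b_2$ be the compressions of this family to the positions
$[0, n)$ and $[n, m)$.
Then $b_2 = b_2' \circ \omega$ for a continuous function $b_2'$ on
$\omega (Q) \subset \R^j$.
The difference $b - (b_1 \oplus b_2)$ is supported on the $4 L$ positions
nearest the two cuts, hence under a constant projection of rank $8 L$.
By (C1) and~(C2), and by counting eigenvalues, we get
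\begin{equation}\label{Eq6}
1_e \precsim (b_1)_+ \oplus (b_2)_+ \oplus 1_{8 L}
\end{equation}
and
\begin{equation}\label{Eq7}
\rank ((b_1)_+) + \rank ((b_2)_+) \leq e + 8 L.
\end{equation}

Restrict to $S = (S^2)^J \subset Q$, and let $\xi$ be the sum of the $| J |$
Hopf bundles over $S$.
The matrix $b_1$ is within $\frac{1}{2}$ of the diagonal matrix with
entries $\kappa ((x_y)_i)$ for $0 \leq i < n$.
Therefore, over $S$,
\[
(b_1)_+ \precsim \xi \oplus 1_{2 (n - | J |)}
\qquad {\text{and}} \qquad
\rank ((b_1)_+) \geq | J |.
\]
By~(\ref{Eq7}), the rank of $(b_2')_+$ is at most $e + 8 L - | J |$ on the
compact set $\omega (S)$, which has dimension at most $j$.
The theorem quoted from \cite{Tm} now gives
\[
(b_2)_+ \precsim 1_{e + 8 L - | J | + 9 j}
\]
over $S$.
Substituting in~(\ref{Eq6}), we find that the trivial bundle of rank $e$
over $S$ embeds in the sum of $\xi$ and a trivial bundle, with a complement
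of rank $2 (n - | J |) + 16 L + 9 j$.
This complement is stably isomorphic to $\xi$, so its rank is at least
$| J |$.
That is,
\[
3 | J | \leq 2 n + 16 L + 9 j.
\]
The constants $C$, $L$, and $j$ do not depend on $n$, so this contradicts
Lemma~\ref{E1}~(1).
Hence $A$ does not have real rank zero.
\QED

\medskip

Two questions remain open.
We do not know a purely dynamical condition which is equivalent to real
rank zero when the mean dimension is positive.
We also do not know whether parts (1) and~(2) of Theorem~\ref{T1} hold for
free minimal actions of $\Z^d$ with $d \geq 2$.
Our construction uses the fact that every continuous function
$X \to U (k)$ defines a cocycle for an action of~$\Z$.

\end{document}
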